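\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\renewcommand{\themaincorollary}{\Alph{maincorollary}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathfrak{X}^1(M)}
\newcommand{\CR}{\mathcal{CR}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conorm}{\mathbf{m}}

\begin{document}

\title[On the first integrals of generic vector fields]{On the first integrals of generic vector fields: Thom's conjecture in the H\"older class}
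\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thom conjectured that a generic vector field on a closed connected manifold has no non-constant continuous first integral. We prove this, in the $C^1$ topology, for H\"older first integrals of any exponent. The same holds for diffeomorphisms.

For an arbitrary prescribed modulus of continuity, we prove that the first integrals of a $C^1$-generic vector field are locally constant on an open and dense set, which contains the complement of the chain recurrent set.

Both results come from a perturbation theorem that joins two given points by a chain of orbits, traversed in either direction, whose gaps are extremely small compared with their number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conserved quantity cuts the phase space into invariant pieces, and finding one is often the first step in the study of a differential equation. It has long been expected that, without some extra structure such as a symplectic form, this step is almost never available. We begin with what is known about this expectation and about its link with symmetries.

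\subsection*{First integrals of generic vector fields}

Let $M$ be a closed connected Riemannian manifold, and let $\X$ be the space of $C^1$ vector fields with the $C^1$ topology. A \emph{first integral} of $X\in\X$ is a continuous function $f\colon M\to\R$ that is constant on every orbit. In an unpublished manuscript, Thom asserted that the following question has a positive answer. See \cite{CDS} for its history, and \cite[Conjecture 1]{Obata} for its formulation in the $C^1$ topology.

\begin{question}[Thom]\label{q.thom}
Is every first integral of a generic vector field constant?
\end{question}

The classical answers rest on Sard's theorem. The arguments of Ma\~n\'e (reproduced in \cite[Section 4]{LOS}) and of Hurley \cite{Hurley} apply to first integrals of class $C^{\dim M}$. Cresson--Daniilidis--Shiota \cite{CDS} reached Lipschitz first integrals that are tame enough to satisfy a nonsmooth Sard theorem, such as those definable in an o-minimal structure. Without any regularity of $f$, the answer is known under assumptions on the dynamics, for instance when a $C^1$-generic vector field has only countably many chain recurrent classes \cite[Section 5]{LOS}.

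Below Lipschitz regularity a new kind of first integral appears. Take a smooth vector field on the circle whose zeros form a middle-third Cantor set. All its Lipschitz first integrals are constant. Yet it has a non-constant H\"older one, made of two Cantor staircases. This function has zero derivative wherever it has a derivative, so no argument about regular values can detect it.

\subsection*{Centralizers}

Smale asked whether a typical system has only the obvious symmetries \cite{Smale}. Bonatti--Crovisier--Wilkinson proved this for $C^1$-generic diffeomorphisms \cite{BCW}. For flows, Leguil--Obata--Santiago \cite{LOS} proved that every $C^1$ vector field commuting with a $C^1$-generic $X$ has the form $fX$, where $f$ is a $C^1$ first integral. They thus reduced Smale's question for $C^1$ vector fields to a case of Question~\ref{q.thom}. In Obata's study of the diffeomorphisms commuting with a flow \cite{Obata}, the remaining obstruction is again a first integral, there only known to be continuous.

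\subsection*{H\"older first integrals}

Our main result answers Question~\ref{q.thom} for all H\"older functions, with no assumption on the dynamics or on the dimension.

\begin{maintheorem}\label{t.holder}
There is a residual subset of $\X$ whose elements have no non-constant H\"older continuous first integral, of any exponent.
\end{maintheorem}

We prove it in an equivalent geometric form, in which the direction of time plays no role.

\begin{maintheorem}\label{t.chains}
There is a residual subset of $\X$ whose elements $X$ have the following property. For all $p,q\in M$ and all $\alpha,\tau>0$, there are points $p=y_0,x_1,y_1,\dots,x_k,y_k,x_{k+1}=q$ such that $x_i$ and $y_i$ lie on the same orbit of $X$ for $1\le i\le k$, and
\[
\sum_{i=0}^{k}d(y_i,x_{i+1})^{\alpha}<\tau .
\]
\end{maintheorem}

The theorem also has a discrete version.

\begin{maincorollary}\label{c.diffeo}
For a $C^1$-generic diffeomorphism $g$ of $M$, every H\"older function $f$ with $f\circ g=f$ is constant.
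\end{maincorollary}

Together with \cite{LOS}, the case of $C^1$ functions in Theorem~\ref{t.holder} gives:

\begin{maincorollary}\label{c.cent}
The $C^1$ vector fields that commute with a $C^1$-generic vector field $X$ are the constant multiples of $X$.
\end{maincorollary}

\subsection*{Arbitrary moduli of continuity}

Outside the chain recurrent set $\CR(X)$ our method works for any modulus of continuity, however weak.

\begin{maintheorem}\label{t.modulus}
Let $\omega$ be a modulus of continuity. There is a residual subset of $\X$ for whose elements $X$ every $\omega$-continuous first integral is locally constant on $M-\CR(X)$ and on the interior of $\CR(X)$. In particular it is locally constant on an open and dense set.
\end{maintheorem}

We do not settle Question~\ref{q.thom} for all continuous functions. The residual set in Theorem~\ref{t.modulus} depends on $\omega$, and on the boundary of $\CR(X)$ we need the H\"older condition. The reason is that we can keep orbits away from a $\rho$-neighborhood of a curve for any multiple of the time $\log(1/\rho)$, but not forever (Lemma~\ref{l.guard}).

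\subsection{General notions on vector fields}

We write $X_t$ for the flow of $X$ and $\mathrm{Zero}(X)$ for its set of zeros. A point is \emph{chain recurrent} if for all $\eps,T>0$ it lies on a closed pseudo-orbit made of orbit arcs of duration at least $T$, with jumps smaller than $\eps$. The \emph{linear Poincar\'e flow} $P^X_t(x)$ is the map induced by $DX_t(x)$ between the normal spaces to $X$ at a regular point $x$ and at $X_t(x)$. An orbit arc joining two transverse discs defines a local diffeomorphism between them, its \emph{holonomy}. For an invertible linear map $A$ we set $\conorm(A)=\|A^{-1}\|^{-1}$.

A \emph{modulus of continuity} is a continuous increasing concave function $\omega\colon[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. Hence $\omega(Ct)\le C\omega(t)$ for $C\ge1$. A function $f$ is \emph{$\omega$-continuous} if $|f(x)-f(y)|\le C\omega(d(x,y))$ for some $C$. Every continuous function on $M$ is $\omega$-continuous for some $\omega$.

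The $C^\infty$ vector fields whose zeros and periodic orbits are all hyperbolic are dense in $\X$, by the Kupka--Smale theorem \cite{PdM}. We call them \emph{smooth Kupka--Smale} vector fields.

\medskip
\noindent{\bf Organization of the paper:} Section~\ref{s.criterion} gives a criterion for the absence of first integrals. Section~\ref{s.generic} states the perturbation result, Theorem~\ref{t.pert}, and deduces from it everything stated above. Section~\ref{s.tools} collects the tools for its proof, which is given in Section~\ref{s.proof}.

\section{A criterion for the absence of first integrals}\label{s.criterion}

The following quantity is a symmetric version of the one behind the strong chain recurrence of Easton \cite{Easton} and Fathi--Pageault \cite{FP}.

\begin{definition}
A \emph{chain of orbits} from $p$ to $q$ is a sequence
\[
p=y_0,\ x_1,y_1,\ \dots,\ x_k,y_k,\ x_{k+1}=q
\]
in which $x_i$ and $y_i$ lie on the same orbit for $1\le i\le k$. Its \emph{cost} is $\sum_{i=0}^k\omega(d(y_i,x_{i+1}))$. We denote by $\delta^\omega_X(p,q)$ the infimum of the costs of such chains.
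\end{definition}

This is a pseudo-distance. It is bounded by $\omega(d(p,q))$ and it vanishes on pairs of points of one orbit.

\begin{lemma}\label{l.crit}
Let $X\in\X$ and $p,q\in M$.
\begin{enumerate}
\item We have $\delta^\omega_X(p,q)=0$ if and only if $f(p)=f(q)$ for every $\omega$-continuous first integral $f$ of $X$.
\item We have $\limsup\delta^\omega_Y(p,q)\le\delta^\omega_X(p,q)$ as $Y\in\X$ tends to $X$ in the $C^0$ topology.
\end{enumerate}
\end{lemma}

\begin{proof}
Summing along a chain gives $|f(p)-f(q)|\le C\delta^\omega_X(p,q)$ for an $\omega$-continuous first integral $f$. Conversely, $\delta^\omega_X(p,\cdot)$ is itself such a first integral. This proves (1).

For (2), fix a chain with $y_i=X_{t_i}(x_i)$ and replace $y_i$ by $Y_{t_i}(x_i)$. By Gronwall's inequality the new cost tends to the old one.
\end{proof}

\section{The generic case}\label{s.generic}

A closed disc $\Sigma$ of codimension one is \emph{wandering} for $X$ if it is transverse to $X$ and no orbit arc of positive duration has both ends in $\Sigma$. Our results are consequences of the next theorem, proved in Section~\ref{s.proof}.

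\begin{theorem}\label{t.pert}
Suppose that $\dim M\ge3$. Let $X$ be a smooth Kupka--Smale vector field, let $p,q\in M$, and let $\omega$ be a modulus of continuity. Assume one of the following:
\begin{itemize}
\item[(H)] $\omega(t)=t^\alpha$ for some $\alpha\in(0,1]$;
\item[(W)] $p$ and $q$ lie in the interior of a smooth wandering disc $\Sigma$.
\end{itemize}
Then for every $\tau>0$, every neighborhood $\mathcal U$ of $X$ in $\X$ contains a vector field $Y$ with $\delta^\omega_Y(p,q)<\tau$.
\end{theorem}

If $\dim M\le2$, Morse--Smale vector fields are open and dense in $\X$ \cite{Peixoto,Pugh}. A first integral of such a field takes finitely many values, since each orbit converges to one of finitely many zeros and periodic orbits. It is therefore constant. By Lemma~\ref{l.crit}, Theorems~\ref{t.holder}, \ref{t.chains} and~\ref{t.modulus} hold in this case, so in their proofs we assume that $\dim M\geq 3$.

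\begin{proof}[Proof of Theorems~\ref{t.holder} and~\ref{t.chains}]
Fix $p,q$ in a countable dense subset of $M$ and integers $k,l\ge1$, and let $\omega(t)=t^{1/k}$. The set $\{X:\delta^\omega_X(p,q)<1/l\}$ is open by Lemma~\ref{l.crit} and dense by Theorem~\ref{t.pert}. Let $X$ belong to all these sets. Since $\delta^\omega_X$ is continuous, it vanishes identically for each $k$. This gives Theorem~\ref{t.chains}, and Lemma~\ref{l.crit} gives Theorem~\ref{t.holder}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.modulus}]
Consider the countable family of Euclidean discs of codimension one with rational data in the charts of a finite atlas. For such a disc $\Sigma$, let $\mathcal W_\Sigma$ be the interior of the set of vector fields for which $\Sigma$ is wandering. Let $p,q$ range over a countable dense subset of the interior of $\Sigma$. By Theorem~\ref{t.pert} and Lemma~\ref{l.crit}, the set
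\[
\{X\in\mathcal W_\Sigma:\delta^\omega_X(p,q)<1/l\}\cup\big(\X-\overline{\mathcal W_\Sigma}\big)
\]
is open and dense. Let $X$ belong to all these sets. If $X\in\mathcal W_\Sigma$, every $\omega$-continuous first integral of $X$ is constant on $\Sigma$.

Let $x\notin\CR(X)$. For some $\eps,T>0$, no closed pseudo-orbit with these parameters passes through $x$. Hence no vector field near $X$ has an orbit arc of duration at least $T$ with both ends very near $x$. Since $x$ is regular and not periodic, shorter arcs cannot join a small transverse disc near $x$ to itself. So $X\in\mathcal W_\Sigma$ for a disc $\Sigma$ of our family whose interior meets the orbit of $x$. Every $\omega$-continuous first integral is then constant near $x$.

Finally, each connected component of $\CR(X)$ lies in one chain recurrent class, and the first integrals of a generic vector field are constant on these classes \cite[Section 5]{LOS}. This handles the interior of $\CR(X)$.
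\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c.diffeo} and~\ref{c.cent}]
Corollary~\ref{c.cent} follows from Theorem~\ref{t.holder} and the result of \cite{LOS} quoted in the introduction.

Define $\delta^\omega_g$ for a diffeomorphism $g$ as for a flow. Lemma~\ref{l.crit} still holds, so by the Baire argument above it is enough to approximate each smooth $g$ by a diffeomorphism with no non-constant H\"older invariant function. Apply Theorem~\ref{t.holder} on the mapping torus of $g$. We get a vector field $Y$, close to the suspension field, with no non-constant H\"older first integral. Its return map to the fiber is $C^1$-close to $g$. A H\"older invariant function of this map extends to a H\"older first integral of $Y$, so it is constant.
\end{proof}

\section{Tools}\label{s.tools}

From now on $X$ is a smooth Kupka--Smale vector field and $m=\dim M-1\ge2$. The standard norm of $\R^m$ is denoted by $|\cdot|$.

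\subsection{Linear lemmas}

The first lemma spreads a displacement over many steps. It plays the role of the linear algebra in Pugh's closing lemma \cite{Pugh,PR}. Its proof is the classical variational one for Lewis weights and radial isotropic position \cite{Lewis,Forster}.

\begin{lemma}\label{l.lewis}
Let $B_1,\dots,B_n\in\mathrm{GL}(m,\R)$. There are a Euclidean norm $\|\cdot\|$ on $\R^m$, numbers $r_j>0$, and operators $Q_j$ that are self-adjoint and non-negative for $\|\cdot\|$, such that $\sum_jQ_j=I$, $\tr Q_j=m/n$, and
\[
r_j\|v\|\le|B_jv|,\qquad |B_jQ_jv|\le\frac mn\,r_j\|v\|\qquad\text{for all }v\in\R^m .
\]
\end{lemma}

\begin{proof}
Let $G_j=B_j^{-1}(B_j^{-1})^{T}$. The function $W\mapsto\sum_j\log\tr(WG_j)$ is proper and bounded below on the positive definite matrices of determinant one. At a minimum, $\sum_jG_j/\tr(WG_j)$ is a multiple of $W^{-1}$. Multiplying by $W$ and taking traces shows that the factor is $n/m$.

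Let $\|v\|^2=v^TWv$, and change coordinates in the common source of the $B_j$ so that $W=I$. Set $r_j=(\tr G_j)^{-1/2}$ and $Q_j=\frac mnr_j^2G_j$. Then $\|B_j^{-1}\|\le1/r_j$ and $B_jQ_j=\frac mnr_j^2(B_j^{-1})^T$, which gives both inequalities.
\end{proof}

Put $S_j=Q_1+\dots+Q_j$, so that $0=S_0\le S_1\le\dots\le S_n=I$. The next lemma shows how to pass from near one point of a row to near the next one without hitting the row. Lengths and scalar products refer to $\|\cdot\|$.

\begin{lemma}\label{l.cross}
There is $c=c(m)\in(0,1/20)$ with the following property. Let $0<\kappa<c$ and $n\ge1/\kappa$. There is a non-empty, open, symmetric set of unit vectors, called \emph{admissible}, such that if $e$ is admissible, $\|v^\pm\|=\kappa$ and $\langle v^-,e\rangle\ge0\ge\langle v^+,e\rangle$, then the points
\[
z_j=v^-+S_j(e+v^+-v^-),\qquad 0\le j\le n,
\]
are at distance at least $c\kappa$ from $\mathbb Ze$. Moreover $\|z_j-S_je\|\le3\kappa$.
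\end{lemma}

\begin{proof}
The last inequality is clear. Let $k=\lceil30\kappa n\rceil\le31\kappa n$. Call $e$ admissible if $\langle S_ke,e\rangle$ and $\langle(I-S_{n-k})e,e\rangle$ both exceed $10\kappa$. Both operators have trace $mk/n$, hence an eigenvalue at least $30\kappa$. Take unit eigenvectors for these eigenvalues, with non-negative scalar product. On their unit bisector both quadratic forms are at least $15\kappa$, so admissible vectors exist.

Since $\langle z_j,e\rangle\in[-3\kappa,1+3\kappa]$, only the distances to $0$ and to $e$ need an estimate. If $j\ge k$, then $\langle z_j,e\rangle\ge7\kappa$. If $j\le k$, then $\|S_j\|\le31m\kappa$, so $z_j$ is within $62m\kappa^2$ of $u=v^-+S_je$. Either $\|S_je\|\le\kappa/2$, and then $\|u\|\ge\kappa/2$, or
\[
\|u\|\ge\langle u,e\rangle\ge\langle S_je,e\rangle\ge\frac{\|S_je\|^2}{\|S_j\|}\ge\frac{\kappa}{124m}.
\]
Thus $\|z_j\|\ge c\kappa$ if $c$ is small enough. The estimate of $z_j-e=v^+-(I-S_j)(e+v^+-v^-)$ is the same, with $-e$ and $I-S_j$ in place of $e$ and $S_j$.
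\end{proof}

The third lemma finds a vector that shrinks, up to small errors, faster than any vector does on its own. The use of small turns for this purpose goes back to Millionshchikov \cite{Mil}.

\begin{lemma}\label{l.contract}
Let $A_1,\dots,A_k\in\mathrm{GL}(m,\R)$ satisfy $\|A_t^{\pm1}\|\le\Lambda$. Let $0=t_0<\dots<t_l=k$ and $\mathbf A_j=A_{t_{j+1}}\cdots A_{t_j+1}$. Let $\eps\in(0,1/2]$ and $K\ge1$ satisfy $\eps(1+\eps)^{t_{j+1}-t_j}\ge2K$ for all $j$. Let $\Phi$ be a linear map from $\R^m$ to a normed space. Then there are non-zero vectors $w_0,\dots,w_k$ with
\[
|w_t-A_tw_{t-1}|\le C\eps|w_t|,\qquad
|w_{t_{j+1}}|\le\frac{\conorm(\mathbf A_j)}K|w_{t_j}|,\qquad
\|\Phi w_0\|\ge\frac\eps2\|\Phi\|\,|w_0|,
\]
where $C$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
Let $\Psi$ be a linear map, let $u$ be a unit vector realizing its norm, and let $w\ne0$. One of the two vectors $w'=w\pm\eps|w|u$ satisfies $\|\Psi w'\|\ge\eps\|\Psi\||w|$. We call it the correction of $w$ for $\Psi$.

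Choose any $w_k\ne0$ and set $w_{t-1}=(1+\eps)A_t^{-1}w'_t$, going backwards. Here $w'_t$ is the correction of $w_t$ for $\mathbf A_j^{-1}$ if $t=t_{j+1}$, and $w_t'=w_t$ otherwise. Then $|w_t-A_tw_{t-1}|\le3\eps|w_t|$ and $|w_{t_j}|\ge2K|w_{t_{j+1}}|/\conorm(\mathbf A_j)$. Finally replace $w_0$ by its correction for $\Phi$. This at most halves its length, and adds to the first error a term bounded by a multiple of $\eps|w_1|$.
\end{proof}

\subsection{Cross sections and perturbations}\label{ss.section}

Let $U_0$ be an open neighborhood of $\mathrm{Zero}(X)$ and let $M_0=M-U_0$. Cover a neighborhood of $M_0$ by flow boxes. Replace their sections, one after another, by small discs slid along the flow so as to miss the previous ones, as in \cite{BW}. This gives finitely many disjoint closed transverse discs, which we identify with disjoint balls of $\R^m$. Let $D$ be the union of their interiors and $D'$ a union of smaller concentric open balls. The construction ensures that, for some $L$, the forward and backward orbits of each point of $M_0$ meet $D'$ at a non-zero time of modulus less than $L$. The first disc and its smaller ball may be prescribed.

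There are constants $\Lambda,C_0\ge1$ such that the following hold for all $Y$ in a $C^1$-neighborhood of $X$.
\begin{itemize}
\item The above property of $D'$ and $L$ remains true for $Y$.
\item The holonomy along an arc in $M_0$ between consecutive visits to $D'$ has derivative $A$ with $\|A^{\pm1}\|\le\Lambda$.
\item Let $N>2L$, and consider an arc $Y_{[s,s']}(x)$ with ends in $D'$, where $s\in[0,L]$, $s'\in[N,N+L]$ and $Y_{[0,s']}(x)\subset M_0$. The derivative $\mathbf A$ of its holonomy satisfies
\begin{equation}\label{e.C0}
\conorm(\mathbf A)\le C_0\,\conorm(P^Y_N(x)),
\end{equation}
where $C_0$ does not depend on $N$. The same holds for $-Y$.
\end{itemize}

For small $\vartheta>0$ the flow embeds $\overline D\times[-2\vartheta,\vartheta]$ in $M$, with $X=\partial_t$. Let $h$ be a smooth compactly supported diffeomorphism of $D$ with $\|Dh-I\|\le1/2$. Let $\chi(t)$ be a fixed smooth function that increases from $0$ to $1$ inside a given interval of length $\vartheta$, and put $h_t=\id+\chi(t)(h-\id)$. The vector field
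\[
\partial_t+\chi'(t)\,(h-\id)\circ h_t^{-1}
\]
has transition map $h$ across the corresponding slab. For $i=0,1$, its $C^i$ distance to $X$ is at most a constant times $\|h-\id\|_{C^i}$.

We denote by $X[h^-,\psi,h^+]$ the vector field obtained by inserting $h^-$, $\psi$, $h^+$ in the slabs $[-2\vartheta,-\vartheta]$, $[-\vartheta,0]$, $[0,\vartheta]$. If $\mathcal R$ is the first return map of $X$ to $D$, that of the new field is $\psi\circ h^-\circ\mathcal R\circ h^+$.

\subsection{Removing sinks and sources}

Near a strong source no two orbits can be brought together in the future. The next lemma says that this is the only obstruction.

\begin{lemma}\label{l.sources}
For each $N>0$ there is a finite set $Z\subset M$ with the following property. For every open set $U\supset U_0\cup Z$ there are $C>0$ and a $C^1$-neighborhood of $X$ such that, for $Y$ in this neighborhood and every arc $Y_{[0,kN]}(x)$ disjoint from $U$,
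\[
\prod_{j=0}^{k-1}\conorm\big(P^Y_N(Y_{jN}(x))\big)\le Ce^k .
\]
The same holds for $-Y$.
\end{lemma}

\begin{proof}
Let $\varphi=\log\conorm(P^X_N)$. Consider the ergodic $X_N$-invariant probability measures $\mu$ carried by orbits contained in $M_0$ and satisfying $\int\varphi\,d\mu\ge1$. All Lyapunov exponents of the linear Poincar\'e flow are positive for such a measure. It is a standard consequence of Pliss's lemma \cite{Pliss} that $\mu$ is then carried by a repelling periodic orbit.

Only finitely many periodic orbits arise in this way. Otherwise a limit of such measures would have an ergodic component of the same kind. A repelling periodic orbit would then be accumulated by other periodic orbits, which is impossible. Let $Z$ contain one point of each of these orbits, and one point of each of the orbits obtained in the same way for $-X$.

There is $k_0$ such that $\sum_{j<k_0}\varphi(X_{jN}(x))<k_0$ whenever $X_{[0,k_0N]}(x)$ avoids $U$. If not, a limit of empirical measures would have an ergodic component as above whose periodic orbit avoids $U$. By compactness the strict inequality persists for $Y$ close to $X$. Cutting a long arc into pieces of duration $k_0N$ finishes the proof.
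\end{proof}

\subsection{Delaying returns}

The following lemma is the key to the recurrent part of the dynamics. It needs no quantitative information on the periodic orbits of $X$.

\begin{lemma}\label{l.guard}
Given $\eta,\beta\in(0,1/8)$ and $H>0$, there is $R>0$ with the following property. Let $\sigma\subset D'$ be a finite union of disjoint compact line segments, such that no orbit arc of $X$ with duration in $(0,R]$ has both ends in $\sigma$. Let $s>0$ be small, let $\rho>0$ be small in terms of $s$, and let $F\subset\sigma$ have at most $\rho^{-1}\log(1/\rho)$ points.

Then there are smooth compactly supported diffeomorphisms $h^\pm$ of $D$, with $\|h^\pm-\id\|_{C^0}\le s$ and $\|Dh^\pm-I\|\le4\eta$, such that all but at most $\rho^{-3\beta}$ points $a\in F$ satisfy:
\begin{quote}
the orbit of $a$ under $X[h^-,\id,h^+]$ does not meet the $\rho\log(1/\rho)$-neighborhood of $\sigma$ in $D$ at any time $0<|t|\le H\log(1/\rho)$.
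\end{quote}
\end{lemma}

\begin{proof}
We fix a small $\lambda\in(0,\eta)$ below, in terms of $m,\eta,\beta$, and take $R=2H\beta^{-1}\log(1/\lambda)$. Let $s_k=\lambda^ks$, and define $k_*$ by $s_{k_*}\ge\rho\log(1/\rho)>s_{k_*+1}$. Let $V$ be the $2s$-neighborhood of $\sigma$. For small $s$ it lies in $D'$, a ball of radius $3s$ meets at most one segment, and no arc of $X$ with duration in $(0,R]$ has both ends in $V$.

\emph{A random diffeomorphism.} Choose smooth functions $\chi_k\colon D\to[0,1]$ that equal $1$ on the $s_k$-neighborhood of $\sigma$, are supported in its $2s_k$-neighborhood, and satisfy $|\nabla\chi_k|\le2/s_k$. Let $\xi_0,\dots,\xi_{k_*}$ be independent and uniformly distributed in the unit ball of $\R^m$. Set
\[
h_k(x)=x+\eta s_k\chi_k(x)\xi_k,\qquad h=h_{k_*}\circ\dots\circ h_1\circ h_0 .
\]
If a point reaches the factor $h_k$ at a place where $\nabla\chi_k\ne0$, it leaves at distance at least $(1-\eta)s_k>2s_{k+1}$ from $\sigma$. The later factors are then the identity near it. So at most one factor contributes to $Dh$, and $\|Dh-I\|\le2\eta$. Also $\|h-\id\|_{C^0}\le s$. Let $h^-$ and $(h^+)^{-1}$ be two independent copies of $h$.

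\emph{The forward orbit of one point.} Fix $a\in F$ and condition on $h^+$. The maps $h^\pm$ are supported in $V$, so visits of the perturbed orbit to $V$ are more than $R$ apart. For small $\rho$, the number of visits at positive times up to $H\log(1/\rho)$ is therefore at most $J=\lfloor\beta k_*\rfloor$. We look only at the first $J$ visits.

Say that the variable $\xi_k$ of $h^-$ is \emph{used} at a visit if the point reaches the factor $h_k$ within $2s_k$ of $\sigma$. If $\xi_{k+1}$ is used, then the point reached $h_k$ within $2s_{k+1}+\eta s_k\le s_k$ of $\sigma$. So $\xi_k$ is used at the same visit, and $h_k$ acts there as the translation by $\eta s_k\xi_k$. In particular, the visit at which $\xi_k$ is first used, and the position of the point just before that use, depend only on $\xi_0,\dots,\xi_{k-1}$.

Let $E_k$ be the event that $\xi_{k+1}$ is used at the visit where $\xi_k$ is first used. It depends only on $\xi_0,\dots,\xi_k$. It requires a uniform point of a ball of radius $\eta s_k$ to fall within $2\lambda s_k$ of a line. Since $m\ge2$,
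\[
\mathbb P(E_k\mid\xi_0,\dots,\xi_{k-1})\le C(\lambda/\eta)^{m-1}\le C\lambda/\eta ,
\]
with $C=C(m)\geq 1$. Hence any $i$ given events $E_k$ hold together with probability at most $(C\lambda/\eta)^i$. We choose $\lambda$ so that $2C/\eta\le\lambda^{-\beta}$.

Suppose that the orbit comes within $s_{k_*}$ of $\sigma$ at one of the first $J$ visits. Then $\xi_{k_*}$ is used. The visit of first use of $\xi_k$ is non-decreasing in $k$, and increases at most $J$ times. So $E_k$ holds for all but at most $J$ indices $k<k_*$. The probability of this is at most
\[
2^{k_*}(C\lambda/\eta)^{k_*-J}\le\lambda^{(1-2\beta)k_*}\le C'\big(\rho\log(1/\rho)\big)^{1-2\beta},
\]
where $C'$ does not depend on $\rho$.

\emph{Conclusion.} The same bound holds for the backward orbit, conditioning on $h^-$ and using the variables of $(h^+)^{-1}$. The expected number of exceptional points of $F$ is thus at most $2C'\rho^{-2\beta}\log^2(1/\rho)$. This is less than $\rho^{-3\beta}$ for small $\rho$, so some choice of $h^\pm$ works.
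\end{proof}

\section{Proof of the perturbation theorem}\label{s.proof}

This section is devoted to Theorem~\ref{t.pert}.

\medskip
\noindent\textbf{Idea of the proof.} We join $p$ to $q$ by orbit arcs and line segments in the cross section, and place about $1/\rho$ points on the segments with spacing $\rho$. Between two consecutive points $a,a'$ we build a \emph{bridge}: an orbit that comes extremely close to the orbit of $a$ in the past and to that of $a'$ in the future. Lemmas~\ref{l.lewis} and~\ref{l.cross} carry the bridge from $a$ to $a'$. Lemmas~\ref{l.contract} and~\ref{l.sources} shrink its distance to the two orbits exponentially. As in \cite{BCW,LOS}, the perturbation is small because it is spread along long tubes.

The difficulty is that all these tubes must be disjoint, although the segments may cross the recurrent set. We show that two tubes can meet only if one of our points returns very close to the segments. Lemma~\ref{l.guard} prevents this, with few exceptions, for as large a multiple of the time $\log(1/\rho)$ as we wish. The two gaps left by a bridge are then smaller than any prescribed power of $\rho$.

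\subsection{Choice of the constants}\label{ss.constants}

Moving $p$ and $q$ slightly, we may assume that they are regular points. In case (H) fix a path of regular points from $p$ to $q$. We make the following choices, in this order.

\begin{enumerate}
\item Let $U_0$ be a union of balls centered at the zeros of $X$, disjoint from the path in case (H), with $\sum\omega(\mathrm{diameter})<\tau/8$. Take $D,D',L,\Lambda,C_0,\vartheta$ as in Subsection~\ref{ss.section}. In case (W) let $\Sigma$ be the first disc, with $p,q$ in its smaller ball.
\item Fix a small $\eps>0$, in terms of $\mathcal U$ and the preceding data. Our final perturbation will have $C^1$ size at most $C\eps$, where $C$ depends only on these data.
\item Let $K=e^2C_0$, and fix $N>2L$ with $\eps(1+\eps)^{N/L-2}\ge2K$. Put $N_*=(N+L)/\vartheta$ and $C_N=4(2\Lambda)^{2N_*}$.
\item Let $Z$ be given by Lemma~\ref{l.sources} for $N$. Let $U$ be the union of $U_0$ and of small balls centered at the points of $Z$, so that the sum of $\omega(\mathrm{diameter})$ over all the balls of $U$ is less than $\tau/4$.
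\item With $c$ from Lemma~\ref{l.cross}, fix $\kappa<\min(c,\eps/(40C_N))$ and an integer $n\ge16m/(c\kappa\eps)$.
\end{enumerate}

\subsection{The segments}

To each $y\in D'$ we attach an open ball $O_y\Subset D'$ centered at $y$.

Suppose first that the forward orbit of $y$ makes at least $n$ further visits to $D'$. Let $B_j$ be the derivative at $y$ of the holonomy to the $j$-th visit, and apply Lemmas~\ref{l.lewis} and~\ref{l.cross} to $B_1,\dots,B_n$. Choose $O_y$ so small that, for every vector field $C^1$-close enough to $X$, the corresponding holonomies $\phi_j$ are defined on $O_y$, take values in a compact subset of $D'$, and satisfy
\begin{equation}\label{e.window}
\|D\phi_j\circ B_j^{-1}-I\|\le\eps\quad\text{on }O_y .
\end{equation}
We call such a ball \emph{active}. A segment in it is \emph{admissible} if its direction is.

Otherwise the forward orbit of $y$ enters $U_0$. Choose $O_y$ so small that all its points enter $U_0$ within a bounded time, for every vector field close enough to $X$. We call such a ball \emph{passive}, and declare all its segments admissible.

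Admissible directions form an open symmetric set, so they contain a basis of $\R^m$. Hence any two points of $O_y$ are joined inside $O_y$ by finitely many admissible segments. By connectedness, $p$ and $q$ are joined by finitely many orbit arcs and admissible segments. In case (W) we use only segments in $\Sigma$. Each segment keeps the data of the ball that contains it, and only finitely many balls are involved.

Now fix $\eta\in(0,\eps)$ so small that the following hold for every field $X^1=X[h^-,\id,h^+]$ with $\|h^\pm-\id\|_{C^1}\le10\eta$.
\begin{itemize}
\item The properties of the balls just used, those of Subsection~\ref{ss.section}, and the conclusion of Lemma~\ref{l.sources} are valid for $X^1$.
\item Let $\phi$ be the holonomy of $X^1$ or $-X^1$ along an arc in $M_0$ of duration at most $N+L$, from a point $b\in D'$ to a point of $D'$. On a ball about $b$ of uniform radius, $\|D\phi\circ D\phi(b)^{-1}-I\|\le\eps$.
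\end{itemize}
The second item holds because these holonomies are $C^1$-close to holonomies of $X$, which are uniformly $C^2$.

In case (H), let $R$ be given by Lemma~\ref{l.guard} for $\eta$, $\beta=\alpha/10$ and $H=3N/\alpha$. In case (W), let $R=1$. We claim that after a small generic move of the endpoints, there are only finitely many non-trivial solutions of
\[
X_t(x)=x',\qquad 0\le t\le R,
\]
with $x$ and $x'$ on the segments. A solution is trivial if $t=0$ and $x=x'$ is taken on the same segment.

Indeed, periodic points in $D$ are countable and $m\ge2$, so generic segments contain none. If $x$ and $x'$ are distinct points of one segment, or belong to two different segments, then moving the endpoints moves $x'$ freely in $D$ while $x$ stays fixed. By parametric transversality, applied to slightly longer segments and times, the solutions generically form a manifold of dimension $3-(m+1)\le0$. Since there are no periodic points on the segments, they also form a compact set. This proves the claim.

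Remove small intervals around the finitely many points involved. We obtain disjoint compact admissible segments $\sigma_1,\dots,\sigma_l$, with union $\sigma$, such that no arc of $X$ with duration in $(0,R]$ has both ends in $\sigma$. If $\sigma_i$ goes from $p_i$ to $q_i$, and if the moves and the removed intervals are small enough, then
\begin{equation}\label{e.links}
\delta^\omega_X(p,p_1)+\sum_{i<l}\delta^\omega_X(q_i,p_{i+1})+\delta^\omega_X(q_l,q)<\tau/4 .
\end{equation}
By Lemma~\ref{l.crit}, the same sum is less than $\tau/2$ for all vector fields in a $C^0$-neighborhood of $X$. Fix $s>0$ as in Lemma~\ref{l.guard}, so small that $X[h^-,\psi,h^+]$ lies in this neighborhood whenever $h^\pm$ and $\psi$ are within $s$ of the identity in the $C^0$ norm.

\subsection{Good points and marked points}

Let $\rho>0$ be small. On each $\sigma_i$ place consecutive points with spacing $\rho$, starting at $p_i$. The spacing is measured in the norm $\|\cdot\|$ of the ball if it is active, and in $|\cdot|$ if it is passive. Let $F$ be the set of these points.

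In case (H), put $T=\alpha^{-1}N\log(1/\rho)$ and let $h^\pm$ be given by Lemma~\ref{l.guard}. In case (W), let $h^\pm=\id$ and let $T$ be a large number, to be chosen after $\rho$. Set $X^1=X[h^-,\id,h^+]$. Until the last subsection, orbits and holonomies are those of $X^1$. Constants in $O(\cdot)$ do not depend on $\rho$, $T$ or $h^\pm$.

A point $a\in F$ is \emph{good} if its orbit does not meet the $\rho\log(1/\rho)$-neighborhood of $\sigma$ in $D$ at any time $0<|t|\le3T$. In case (H) all but at most $\rho^{-3\beta}$ points are good. In case (W) all points are good, because $\Sigma$ is wandering.

A point $a\in F$ is \emph{marked} if its orbit meets $U$ at some time $|t|\le T$. All points on passive segments are marked.

\subsection{Bridges}

Let $a$ and $a'=a+\rho e$ be consecutive points on a segment, both good and unmarked. The segment is then active and $e$ is admissible. We construct a pseudo-orbit, the \emph{bridge} from $a$ to $a'$. Each of its jumps takes place in $D$, inside a ball that we call the \emph{support} of the jump.

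\subsubsection*{The two ends}
Let $b_0=\phi_n(a')$, and let $b_1,b_2,\dots$ be the next visits of this orbit to $D'$. Let $t_j$ be the first index for which the time from $b_0$ to $b_{t_j}$ is at least $jN$. We stop at the last index $k=t_j$ for which the time from $a'$ to $b_k$ is at most $T$. Each block of indices $(t_j,t_{j+1}]$ has between $N/L-2$ and $N_*$ elements.

Let $A_t$ be the derivative of the holonomy from $b_{t-1}$ to $b_t$. Apply Lemma~\ref{l.contract} with $\Phi=B_n^{-1}$, viewed as a map into $(\R^m,\|\cdot\|)$. Multiply the resulting vectors $w_t$ by a common real number so that
\[
v^+=\rho^{-1}B_n^{-1}w_0\quad\text{satisfies}\quad\|v^+\|=\kappa,\quad\langle v^+,e\rangle\le0 .
\]
The point $a'$ is unmarked. So \eqref{e.C0}, Lemma~\ref{l.sources} and $K=e^2C_0$ give
\begin{equation}\label{e.decay}
|w_{t_j}|=O(\rho e^{-j}),\qquad\text{and in particular}\qquad|w_k|=O(\rho e^{-T/N}).
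\end{equation}

Do the same in backward time, starting from $b^-_0=a$, with $\Phi$ the identity map into $(\R^m,\|\cdot\|)$. This gives points $b^-_t$ and vectors $w^-_t$ with the same estimates. We normalize them so that $v^-=\rho^{-1}w^-_0$ satisfies $\|v^-\|=\kappa$ and $\langle v^-,e\rangle\ge0$.

\subsubsection*{The middle part}
Let $z_j$ be the points of Lemma~\ref{l.cross} for $e$ and $v^\pm$. The bridge passes through $a+\rho z_0=a+w^-_0$. For $1\le j\le n$ it arrives at $\phi_j(a+\rho z_{j-1})$ and jumps to $\phi_j(a+\rho z_j)$. By Lemma~\ref{l.lewis} and \eqref{e.window}, this jump has size at most $4m\rho r_j/n$.

Its support is the ball of radius $c\kappa\rho r_j/4$ about $\phi_j(a+\rho z_j)$. By the choice of $n$, the jump is at most $\eps$ times this radius. The preimage of the support by $\phi_j$ lies within $\|\cdot\|$-distance $c\kappa\rho/2$ of $a+\rho z_j$. By Lemma~\ref{l.cross}, this preimage contains no point of $F$.

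\subsubsection*{The forward and backward parts}
The middle part ends at $\phi_n(a'+\rho v^+)$, which is within $\eps|w_0|$ of $b_0+w_0$ by \eqref{e.window}. The bridge then follows the orbit of $a'$. For $1\le t\le k$, when it arrives near $b_t$, it jumps to $b_t+w_t$.

By Lemma~\ref{l.contract} and the choice of $\eta$, this jump has size at most $C\eps|w_t|$, with $C=C(\Lambda)$. Its support is the ball $B(b_t+w_t,|w_t|/2)$, which lies in $B(b_t,2|w_t|)$ and does not contain $b_t$. The backward part is defined in the same way from $a+w_0^-$, with time reversed.

\begin{claim}\label{cl.tube}
Fix $Q\ge2$, and let $\rho$ be small. The backward orbit of any point of $B(b_t,Q|w_t|)$ follows the orbit of $a'$ back to a point $z\in D$ near $a'$, staying at distance $O(\rho)$ and with a time shift $O(\rho)$. If $Q=2$, then $\|z-a'\|\le\rho/10$. The same holds for the backward part, with $a$ in place of $a'$.
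\end{claim}

\begin{proof}
Let $t_j<t\le t_{j+1}$. Since $|w_t|\le(2\Lambda)^{N_*}|w_{t_j}|$, the ball is carried back into $B(b_{t_j},\frac Q2C_N|w_{t_j}|)$. The inverse holonomy of the preceding block is $2/\conorm(\mathbf A_{j-1})$-Lipschitz there. Lemma~\ref{l.contract} and $K\ge2$ give $2|w_{t_j}|/\conorm(\mathbf A_{j-1})\le|w_{t_{j-1}}|$. By induction the ball is carried into $B(b_{t_i},\frac Q2C_N|w_{t_i}|)$ for every $i\le j$. By \eqref{e.decay} these radii have sum $O(\rho)$. This justifies the use of the linear estimates and bounds the distance and the time shift.

For $Q=2$, the last inequality of Lemma~\ref{l.contract} gives $\|\Phi\||w_0|\le2\kappa\rho/\eps$. Hence
\[
\|z-a'\|\le2\|\Phi\|\,C_N|w_0|\le4C_N\kappa\rho/\eps\le\rho/10.\qedhere
\]
\end{proof}

\subsection{The bridges do not interfere}

Let $\mathcal E\subset D\times\R$ be the set of pairs $(z,u)$ of the following three kinds. To each pair we attach a good point and a \emph{width}.
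\begin{enumerate}
\item The point $z$ is good and $|u|\le T$. We attach $z$ and the width $0$.
\item A bridge starts at $a$, $\|z-a\|\le2\rho$, and $u$ lies between $0$ and the time at which $z$ reaches $\phi_n(z)$. We attach $a$ and the width $\rho$.
\item The point $z$ comes from $B(b_t,2|w_t|)$ as in Claim~\ref{cl.tube}, and $u$ lies between the times at which its orbit passes near $b_{t-1}$ and near $b_t$. We attach $a'$ and the width $|w_t|$. We also include the analogous pairs, with $u\le0$, for the backward parts.
\end{enumerate}
In every case $z$ is within $O(\rho)$ of $\sigma$. The arc from $z$ to $X^1_u(z)$ follows the orbit of the attached point at distance $O(\rho)$, and ends within $O(\text{width})$ of it. Moreover, any point within $O(\text{width})$ of this end is carried along that orbit to within $O(\rho)$ of the attached point. For the third kind this is Claim~\ref{cl.tube}. For the second kind the arc has bounded duration.

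\begin{claim}\label{cl.inj}
For small $\rho$, the map $(z,u)\mapsto X^1_u(z)$ is injective on $\mathcal E$.
\end{claim}

\begin{proof}
Suppose that $X^1_u(z)=X^1_{u'}(z')$ with $u>u'$, and let $a_1,a_2$ be the good points attached to the two pairs. Then $z'=X^1_{u-u'}(z)$. Both $z$ and $z'$ lie in $D$, so $u-u'\ge\vartheta$.

If $u'\ge0$, then $z'$ lies on the arc from $z$ to $X^1_u(z)$. So the forward orbit of $a_1$ meets $D$ within $O(\rho)$ of $\sigma$, at a time close to $u-u'$. This contradicts the fact that $a_1$ is good. The case $u\le0$ is symmetric.

If $u>0>u'$, the forward orbit of $a_1$ and the backward orbit of $a_2$ come within a constant times the larger of the two widths. Suppose that the larger width is that of $(z',u')$. Then the orbit of $a_1$ follows that of $a_2$ forward, and meets $D$ within $O(\rho)$ of $a_2$, at a time close to $u-u'\le2T+1$. Again this is impossible for a good point. If the larger width is that of $(z,u)$, the same argument in backward time contradicts the fact that $a_2$ is good.
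\end{proof}

All the bridges, all the supports, and the arcs $X^1_{[-T,T]}(a)$ of good points lie in the image of $\mathcal E$. So we can examine them in the coordinates $(z,u)$. There a bridge has constant $z$ between two jumps, and each support is a piece of the graph of a hitting time. We observe the following.
\begin{itemize}
\item Bridges on different segments are far apart.
\item On one segment, the middle parts use the same hitting times. Between the same two hitting times, the $z$-coordinates of two different bridges differ by at least $(1-6\kappa)\rho$ in the norm $\|\cdot\|$, by Lemma~\ref{l.cross}. The supports have radius at most $c\kappa\rho/2$ in this coordinate.
\item The forward parts come after the middle parts, and the backward parts come before them. By Claim~\ref{cl.tube}, the forward parts of different bridges have $z$-coordinates in disjoint balls, and so do the backward parts.
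\item Different supports of one bridge belong to different hitting times.
\item The $z$-projection of a support contains no point of $F$.
\end{itemize}
Therefore the supports are pairwise disjoint. Each is met by exactly one bridge, exactly once, at the corresponding jump. No support meets the arc $X^1_{[-T,T]}(a)$ of a good point.

\subsection{End of the proof of Theorem~\ref{t.pert}}

Each jump is at most $C\eps$ times the radius of its support, and one of its ends is the center. So it is performed by a smooth diffeomorphism supported in that ball, whose derivative is within $C'\eps$ of the identity. Here $C'$ depends only on $\Lambda$. Let $\psi$ be the composition of all these diffeomorphisms, and set
\[
Y=X[h^-,\psi,h^+].
\]
The supports are disjoint, so $\|D\psi-I\|\le C'\eps$ and $\|\psi-\id\|_{C^0}=O(\rho)$. Thus $Y\in\mathcal U$, and the sum in \eqref{e.links} is less than $\tau/2$ for $Y$.

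Every bridge is now an orbit arc of $Y$, and the arcs $X^1_{[-T,T]}(a)$ of good points are still orbit arcs of $Y$. By \eqref{e.decay}, if a bridge joins $a$ to $a'$, then
\begin{equation}\label{e.bridge}
\delta^\omega_Y(a,a')=O\big(\omega(\rho e^{-T/N})\big).
\end{equation}

List the points of $F$ in order along $\sigma_1,\dots,\sigma_l$. Assign to each good marked point one ball of $U$ that its orbit meets in $[-T,T]$. Two points with the same ball are at $\delta^\omega_Y$-distance at most $\omega$ of its diameter. Go through the list. On reaching a good marked point, pass directly to the last point with the same ball, and continue from there. Each ball is used at most once, so these passages cost less than $\tau/4$ in total. They leave at most two good marked points for each ball.

Each remaining step within a segment is either a bridge, or has an end that is not good, or has an end among the remaining good marked points. A step that is not a bridge costs $O(\omega(\rho))$, and so does the step from the last point of $F\cap\sigma_i$ to $q_i$. There are $O(1/\rho)$ bridges. Let $\nu$ be the number of points that are not good. With \eqref{e.bridge} we get
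\[
\delta^\omega_Y(p,q)\le\frac{3\tau}4+O\big((1+\nu)\,\omega(\rho)\big)+O\big(\rho^{-1}\omega(\rho e^{-T/N})\big).
\]

In case (H) we have $\nu\le\rho^{-3\alpha/10}$ and $e^{-T/N}=\rho^{1/\alpha}$. The two error terms are $O(\rho^{7\alpha/10})$ and $O(\rho^{\alpha})$, so $\delta^\omega_Y(p,q)<\tau$ for small $\rho$.

In case (W) we have $\nu=0$. We first choose $\rho$ so that the first error term is less than $\tau/8$, and then $T$ so that the second one is too. This completes the proof. \qed

\end{document}
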